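\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Mass}{{\bf M}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cB}{{\cal B}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\begin{center}\LARGE\bf Lipschitz and smooth calibrations\\ of area-minimizing hypersurfaces\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The least area problem in codimension one is dual to a maximal flow problem. Its solutions, the {\em calibrations}, have been known since Federer's work to exist as bounded measurable fields. We determine how regular they can be chosen on a closed oriented Riemannian manifold of dimension $n$.

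Every cohomology class of degree $n-1$ and unit norm contains a canonical calibration which is locally Lipschitz outside a closed set of dimension at most $n-8$. No calibration of the class is continuous at a point of this set. Both the Lipschitz regularity and the dimension are optimal. Moreover, an area-minimizing integral cycle has a $C^\infty$ calibration if and only if all minimizers in its homology class are smooth. In particular, for $n\le7$ every homologically area-minimizing closed hypersurface is calibrated by a smooth form.
\end{abstract}

\section{Introduction}
\subsection{Motivation}
Let $\Sigma$ be a closed hypersurface with unit normal $\nu$ in a closed oriented Riemannian manifold $M$ of dimension $n$. Suppose that a smooth vector field $Z$ on $M$ satisfies
\begin{equation}\label{cal}
\dv Z=0,\qquad |Z|\le1,\qquad Z=\nu\ \text{ on }\Sigma .
\end{equation}
The flux of $Z$ through any homologous hypersurface equals the area of $\Sigma$, so $\Sigma$ has least area in its class. We ask about the converse: does every area-minimizing hypersurface admit such a field?

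The question has a companion in which no hypersurface is given. Prescribe the flux through every homology class, and look for a divergence free field with these fluxes and with least supremum norm. Can it be chosen continuous? Can it be chosen Lipschitz, so that it generates a flow?

For $n=2$ a divergence free field is locally a rotated gradient, and $|Z|\le1$ says that the potential is a subsolution of the eikonal equation. Both questions then belong to Hamilton--Jacobi theory. For $n\ge3$ there is no scalar potential and no Hopf--Lax formula.

\subsection{Historical Background}
Federer [F] proved in 1974 that both problems have bounded measurable solutions. Smooth solutions of \eqref{cal} are the codimension one calibrations of Harvey and Lawson [HL]. The duality is also known as the continuous max flow--min cut theorem [St], and it underlies the ``bit threads'' of Freedman and Headrick [FH].

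For curves the regularity theory is well developed. Wolansky [W] studied optimal transport for a mechanical Lagrangian through the dual problem on Hamilton--Jacobi subsolutions. He obtained a dual optimizer from a strictly convex perturbation, and showed that its gradient is locally Lipschitz on a contact set which carries all the minimizers. Fathi and Siconolfi [FS] constructed $C^1$ critical subsolutions, and Bernard [Be] constructed $C^{1,1}$ ones. Bernard's theorem gives Lipschitz calibrations when $n=2$.

For $n\ge3$ much is known about the minimizers and less about the fields. Auer and Bangert [AB] described real minimizing cycles as measured laminations. Bangert and Cui [BC] obtained laminations from optimal calibrations whose regularity is assumed. Backus [Ba], working with measurable calibrations for $n\le7$, showed that the hypersurfaces calibrated by all calibrations of a class form a lamination. Chambolle, Goldman and Novaga [CGN] studied Lebesgue points of calibrating fields in dimensions two and three. Zhang [Z] constructed smooth calibrations after a change of the metric. On the negative side, Liu [L] showed that minimizers of higher codimension need not be calibrated at all. Answering a question of Freedman, he also showed that the calibrations of a smooth minimizing hypersurface can be forced to have singularities.

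To my knowledge, the existence of even a continuous calibration for a general metric has remained open in both problems for $3\le n\le7$, and no partial regularity theorem was available for $n\ge8$.

\subsection{Objectives and main results}
We consider three problems.
\begin{description}
\item[C: The cut problem.] Minimize the mass of an $(n-1)$-cycle in a given homology class.
\item[F: The flow problem.] Find a divergence free field with $|Z|\le1$ in a given cohomology class of unit norm.
\item[B: The strictly concave flow problem.] Among the solutions of {\bf F}, maximize $\int_M\sqrt{1-|Z|^2}$.
\end{description}
We shall prove the following.
\begin{description}
\item[1)] Problem {\bf B} has a unique solution $X$. It is locally Lipschitz outside a closed set $S$ of dimension at most $n-8$. Every solution of {\bf F} is discontinuous at every point of $S$.
\item[2)] There is a closed contact set $K$ which carries all the corresponding solutions of {\bf C}. Off $K$, the field $X$ is smooth and $|X|<1$.
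\item[3)] In an integral homology class, a singular solution of {\bf C} is the only obstruction to a smooth solution of \eqref{cal}. For $n\le7$ there is no obstruction.
\end{description}

The plan resembles that of [W]: perturb to a strictly convex problem, solve its dual, pass to the limit, and study the contact set by a comparison from two sides. Here the perturbed problem is the minimal surface equation in $M\times\R$. The role of the forward and backward solutions of [W] is played by two vertical cylinders, the limits of a minimal graph translated upwards and downwards. They control the curvature of the graph. A Harnack inequality then turns the curvature bound into a Lipschitz bound on $M$, however steep the graph is.

Several tools come from elsewhere. The duality between {\bf B} and minimal graphs is due to Temam (see [ET, Ch.~V]), and nonlinear equations in a cohomology class appear in [SS]. Limits of graphs with infinite values go back to Jenkins--Serrin and Miranda (see [G, Ch.~16]). Solomon [So] used Harnack's inequality to show that a minimal foliation has a Lipschitz normal. The estimate of $\dim S$ adapts an argument of Chodosh, Mantoulidis and Schulze [CMS] for families of disjoint minimizers.

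Section~2 sets up the duality and Section~3 states the Main Theorem. Section~4 treats the perturbed problem. In Section~5 we list the auxiliary lemmas, prove them, and deduce the theorem. Two routine arguments are left to the Appendix.

\begin{center}{\bf List of symbols and definitions}\end{center}
\begin{itemize}
\item $(M,g)$ is a closed, connected, oriented $C^\infty$ Riemannian manifold of dimension $n\ge2$ and volume $|M|$. We write $H^1=H^1(M;\R)$.
\item $|\Sigma|$ is the area of a hypersurface, and $\dim$ is Hausdorff dimension.
\item For a set $P$ of locally finite perimeter in an open set $B$, $\partial P$ is the support in $B$ of $|D1_P|$, and $\nu$ is the outer normal.
\item A point of $\partial P$ is {\em regular} if $\partial P$ is a smooth hypersurface near it, and {\em singular} otherwise.
\item $P$ is {\em minimizing} if no compactly supported change lowers its perimeter.
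\end{itemize}

\section{Cuts, flows and calibrated sets}
\begin{definition}
A {\em cut} is a measure-valued form $T=\eta+Du$, where $\eta$ is a smooth closed $1$-form and $u\in BV(M)$. Its class is $[T]=[\eta]\in H^1$, and its mass $\Mass(T)$ is its total variation. The stable norm is
$$\|h\|=\inf\{\Mass(T)\ ;\ [T]=h\}.$$
\end{definition}
By approximation, smooth cuts give the same infimum. Under Poincar\'e duality the cuts are the real $(n-1)$-cycles of finite mass. On a small ball a cut has a primitive $v\in BV$, and the integral cycles are the cuts with integer-valued local primitives. A closed cooriented hypersurface $\Sigma$ is the cut $\nu^\flat\,{\cal H}^{n-1}|_\Sigma$.

\begin{definition}
A {\em flow} is a bounded measurable vector field $Z$ with $\dv Z=0$ in distributions. It is a {\em calibration} if $|Z|\le1$ a.e. The class $[Z]\in(H^1)^*$ of a flow on $M$ is given by $\pair{[Z]}{[\eta]}=\int_M\eta(Z)$. We write $\|\cdot\|_*$ for the norm dual to $\|\cdot\|$, and $\cZ(\rho)$ for the set of calibrations of class $\rho$.
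\end{definition}
The map $Z\mapsto\iota_Z{\rm vol}$ identifies flows with closed $(n-1)$-forms, and $(H^1)^*$ with $H^{n-1}(M;\R)$. For a smooth flow, $\pair{[Z]}{[\Sigma]}=\int_\Sigma Z\cdot\nu$.

We use the following classical facts. For (G1) and (G2) see [G] and [Si1].
\begin{description}
\item[(G1)] A sequence of sets which are minimizing for smoothly converging metrics has a subsequence converging in $L^1_{loc}$ to a minimizing set. The boundaries converge locally in the Hausdorff sense, and smoothly near each regular point of the limit. Compactness and Hausdorff convergence of the supports also hold for minimizing integral cycles in a fixed class.
\item[(G2)] The blow-ups of a minimizing set at a boundary point are minimizing cones. The point is regular if and only if one of them is a half-space. In ambient dimension $m$, the singular set has dimension at most $m-8$ and is empty for $m\le7$. A minimizing cone with nonempty boundary which contains, or is contained in, a half-space is a half-space. A continuous function on $\R^{m-1}$ with minimizing epigraph is smooth.
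\item[(G3)] The regular part of a minimizing boundary in $\R^n$ is connected [BG]. Two minimizing boundaries with disjoint regular parts are disjoint [Si2].
\item[(G4)] If $u$ solves the minimal surface equation on a small ball of $M$, then each derivative of $u$ is bounded on compact subsets in terms of $\sup|u|$ ([Sp] and Schauder theory).
\item[(G5)] Every integral class $h$ contains an integral cycle of mass $\|h\|$ [F]. We call such cycles the {\em minimizers} of $h$.
\end{description}

\begin{definition}
Let $Z$ be a calibration on an open set $B$. For $P\subset B$ and $0\le\zeta\in C^1_c(B)$ put
$$\Exc_Z(P;\zeta)=\int\zeta\,d|D1_P|-\int_PZ\cdot\nabla\zeta .$$
We say that $Z$ {\em calibrates} $P$ in $B$ if $\Exc_Z(P;\zeta)=0$ for all such $\zeta$.
\end{definition}
For continuous $Z$ the excess equals $\int\zeta\,(1-Z\cdot\nu)\,d|D1_P|$.

\begin{lemma}\label{basic}
(a) The excess is nonnegative. It is lower semicontinuous when the sets converge in $L^1_{loc}$, the fields weakly-$*$ and the metrics smoothly. Calibrated sets are minimizing.

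(b) If $Z$ calibrates $P$ and $x\in\partial P$ is a Lebesgue point of $Z$, then $x$ is regular and $Z(x)=\nu(x)$.

(c) If $Z$ calibrates $P$ and $P'$, and $x$ is a regular point of both boundaries, then $P=P'$ near $x$.
\end{lemma}
\begin{proof}
(a) For smooth $v$ we have $\int vZ\cdot\nabla\zeta=-\int\zeta Z\cdot\nabla v\le\int\zeta|\nabla v|$. Strict approximation of $1_P$ gives $\Exc_Z\ge0$. The first term of the excess is lower semicontinuous and the second is continuous. A change of $P$ inside the interior of $\{\zeta=1\}$ does not affect the second term, so it cannot lower the perimeter of a calibrated set.

(b) By (a), a tangent cone at $x$ is calibrated by the constant field $Z(x)$. Its normal is therefore $Z(x)$ almost everywhere, and it is a half-space.

(c) Blowing up at a common regular point gives two half-spaces $H,H'$ calibrated by one field. They are not complementary, since their excesses would then add up to $2\int_{\partial H}\zeta$. By submodularity of the perimeter,
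$$\Exc(H\cap H';\zeta)+\Exc(H\cup H';\zeta)\le\Exc(H;\zeta)+\Exc(H';\zeta)=0 .$$
So $H\cap H'$ is minimizing, and $H=H'$ by (G2). Thus the normals agree at all common points near $x$. Write the two boundaries as graphs. Their difference $w$ solves a linear elliptic equation, and $\nabla w=0$ wherever $w=0$. If $w\not\equiv0$ near $x$, Hopf's lemma on a ball in $\{w\ne0\}$ touching $\{w=0\}$ gives a contradiction.
\end{proof}

\begin{lemma}\label{coarea}
Let $Z$ be a calibration on $M$, $T$ a cut, and $v$ a primitive of $T$ on a ball $B$. For $\zeta\in C_c^1(B)$ with $0\le\zeta\le1$,
$$\int_\R\Exc_Z(\{v<s\};\zeta)\,ds\le\Mass(T)-\pair{[Z]}{[T]} .$$
If the right side is zero, then $Z$ calibrates every set $\{v<s\}$.
\end{lemma}
\begin{proof}
By the coarea formula and $\dv Z=0$, the left side is $\int\zeta\,d|T|+\int vZ\cdot\nabla\zeta$. For $T=\eta+Du$ this equals
$$\int\zeta\,d|T|-\int\zeta\,\eta(Z)+\int uZ\cdot\nabla\zeta .$$
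Complete $\zeta$ to a partition of unity subordinate to balls. The corresponding terms are nonnegative and add up to the right side. If that side is zero, almost every sublevel set is calibrated. The others are increasing limits of calibrated ones.
\end{proof}

\section{Main results}
Fix $\rho$ with $\|\rho\|_*=1$.
\begin{definition}[the contact set]
A subset $P$ of an open set $B\subset M$ is {\em $\rho$-calibrated} if every $Z\in\cZ(\rho)$ calibrates it in $B$. Let $K$ be the union of the boundaries $\partial P$ over all such pairs $(P,B)$, and $S\subset K$ the union of their singular sets.
\end{definition}
For $n\le7$ this is a local version of the definition of the lamination in [Ba].
\begin{definition}[problem {\bf B}]
For a calibration $Z$ put $\cB(Z)=\int_M\sqrt{1-|Z|^2}$.
\end{definition}
An integral cycle is called {\em smooth} if it is a finite sum of disjoint, closed, embedded, cooriented smooth hypersurfaces with positive integer multiplicities.

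\medskip\noindent{\bf Main Theorem:} {\it Let $\|\rho\|_*=1$. Then $\cB$ has a unique maximizer $X$ on $\cZ(\rho)$, and the following hold.
\begin{description}
\item[i)] $S$ is closed. It is empty if $n\le7$, and $\dim S\le n-8$ otherwise. No calibration of class $\rho$ has a Lebesgue point in $S$.
\item[ii)] $X$ is locally Lipschitz on $M\setminus S$. If $n\le7$, its Lipschitz constant is bounded in terms of $(M,g)$ alone, and $X$ generates a flow of volume preserving bi-Lipschitz homeomorphisms.
\item[iii)] $K$ is closed and contains the support of every cut with $\Mass(T)=\pair\rho{[T]}$. On $K\setminus S$ the field $X$ is the unit normal of the $\rho$-calibrated boundaries. On $M\setminus K$ it is $C^\infty$ and $|X|<1$.
\item[iv)] For an integral class $h\ne0$ the following are equivalent:
\begin{description}
\item[(a)] there is a $C^\infty$ calibration $Z$ with $\pair{[Z]}h=\|h\|$;
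\item[(b)] there is a continuous calibration $Z$ with $\pair{[Z]}h=\|h\|$;
\item[(c)] all minimizers of $h$ are smooth.
\end{description}
Such a field solves \eqref{cal} for every minimizer of $h$. If $n\le7$, all three statements hold.
\item[v)] For each $n\ge2$ there are an analytic metric on the $n$-torus and a class of unit norm containing no $C^1$ calibration. For each $n\ge8$ there is an example with $\dim S=n-8$.
\end{description}}

\section{Dual representation}
\subsection{The perturbed cut problem}
For a smooth closed $1$-form $\omega$ put
$$W=\sqrt{1+|\omega|^2},\qquad X_\omega=\omega^\sharp/W .$$
We replace the mass $\int|\omega|$ by the strictly convex functional $\int W$. Its Euler--Lagrange equation within a class is
\begin{equation}\label{mse}
d\omega=0,\qquad\dv X_\omega=0 .
\end{equation}
For a local primitive of $\omega$ this is the minimal surface equation. The next statement is proved in the Appendix.
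\begin{proposition}\label{exist}
Every $h\in H^1$ contains a smooth solution of \eqref{mse}.
\end{proposition}
By convexity, this solution minimizes $\int W$ in $h$.

\subsection{The perturbed flow problem}
The Cauchy--Schwarz inequality gives, for $|Z|\le1$,
\begin{equation}\label{cs}
\sqrt{1-|Z|^2}+\omega(Z)\le W,\qquad\text{with equality for }Z=X_\omega .
\end{equation}
\begin{lemma}\label{lambda}
For $0<\lambda<1$ there is a solution $\omega_\lambda$ of \eqref{mse} whose field $X_\lambda=X_{\omega_\lambda}$ has class $\lambda\rho$. It satisfies $\cB(X_\lambda)\ge\cB(Z)$ for all $Z\in\cZ(\rho)$, and
\begin{equation}\label{gap}
\Mass(\omega_\lambda)-\pair\rho{[\omega_\lambda]}\le|M| .
\end{equation}
\end{lemma}
\begin{proof}
The function ${\cal A}(h)=\min_{\omega\in h}\int W$ is finite and convex, and
$${\cal A}(h)-\lambda\pair\rho h\ge(1-\lambda)\|h\| .$$
So the left side attains its minimum. Let $\omega_\lambda$ solve \eqref{mse} in a minimizing class. It minimizes $\int W-\lambda\pair\rho{[\omega]}$ among all smooth closed forms, and the first variation gives $[X_\lambda]=\lambda\rho$.

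If $Z\in\cZ(\rho)$, then $\lambda Z$ and $X_\lambda$ have the same class. Integrating \eqref{cs} gives $\cB(X_\lambda)\ge\cB(\lambda Z)\ge\cB(Z)$. Finally, $\lambda\pair\rho{[\omega_\lambda]}=\int(W-1/W)\ge0$. Hence
$$\pair\rho{[\omega_\lambda]}\ge\int(W-1/W)\ge\Mass(\omega_\lambda)-|M| .\qedhere$$
\end{proof}

\begin{corollary}\label{limit}
As $\lambda\to1$, the fields $X_\lambda$ converge weakly-$*$ to the unique maximizer $X$ of $\cB$ on $\cZ(\rho)$.
\end{corollary}
\begin{proof}
Every weak-$*$ limit point lies in $\cZ(\rho)$. It is a maximizer, since $\cB$ is concave and strongly continuous in $L^2$, hence weakly upper semicontinuous. Strict concavity gives uniqueness.
\end{proof}

\section{Proof of main results}
\subsection{On minimal graphs and calibrated hypersurfaces}
Let $\omega$ solve \eqref{mse}. The graphs of its local primitives are minimal in $M\times\R$ and differ by vertical translations. Their induced metric $\hat g=g+\omega\otimes\omega$ and the length $|A|$ of their second fundamental form are therefore defined on all of $M$. A hat refers to $\hat g$. Since vertical translations are isometries, $\psi=1/W$ solves the Jacobi equation
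\begin{equation}\label{jacobi}
\hat\Delta\psi+\big(|A|^2+\Ric(X_\omega,X_\omega)\big)\psi=0 .
\end{equation}
The point of the first lemma is that its constant does not depend on $W$.

\begin{lemma}\label{lip}
If $\omega$ solves \eqref{mse} and $|A|\le\kappa$ on the ball $B(x,r)$, then $|\nabla X_\omega|(x)\le C(M,g,\kappa,r)$.
\end{lemma}

The second lemma describes what happens where the slope or the curvature becomes large.

\begin{lemma}\label{two}
Let $\omega_j$ solve \eqref{mse}, let $x_j\to x$, and let $B$ be a small ball about $x$. There are minimizing sets $P_-\subset P_+$ in $B$ with the following properties.
\begin{description}
\item[(a)] If $W_j(x_j)\to\infty$, then $x\in\partial P_-\cup\partial P_+$.
\item[(b)] If $|A_j|(x_j)\to\infty$, then $x$ is a singular point of $\partial P_-$ or of $\partial P_+$.
\item[(c)] If $\omega_j=\omega_{\lambda_j}$ as in Lemma~\ref{lambda}, then $P_-$ and $P_+$ are $\rho$-calibrated.
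\end{description}
\end{lemma}

The set $S$ may collect the singularities of uncountably many hypersurfaces, so its dimension is not controlled by (G2) alone. We use two more lemmas.

\begin{lemma}\label{cones}
Let $C,C'\subset\R^n$ be minimizing cones, both singular at $0$. If one field calibrates both $C$ and $y+C'$, then $C+ty=C$ for all $t\in\R$.
\end{lemma}

\begin{lemma}\label{dim}
Let $n\ge8$ and let $Z$ be a calibration on $M$. The set $S(Z)$ of all singular boundary points of sets calibrated by $Z$ in open subsets of $M$ has dimension at most $n-8$.
\end{lemma}

The last two lemmas serve for part (iv).

\begin{lemma}\label{collar}
Let $\Sigma$ be a closed, connected, cooriented smooth hypersurface of least area in its class. A neighborhood of $\Sigma$ has a smooth foliation by graphs $\Sigma_t$ over $\Sigma$, $|t|<\tau$, with $\Sigma_0=\Sigma$. It also carries a smooth calibration $X_\Sigma$ such that
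$$\{|X_\Sigma|=1\}=\bigcup_{t\in I}\Sigma_t,\qquad I=\{t\ ;\ |\Sigma_t|=|\Sigma|\},$$
and $X_\Sigma$ is the unit normal of $\Sigma_t$ for $t\in I$.
\end{lemma}

\begin{lemma}\label{smooth}
Let $Z$ be a calibration on $M$ which is smooth outside a compact set $N$. Suppose that $|Z|\le1-\varepsilon$ a.e.\ on an open set $O\supset N$, where $\varepsilon>0$. Then some smooth calibration agrees with $Z$ outside $O$.
\end{lemma}
Lemma~\ref{smooth} is proved in the Appendix.

\subsection{Proof of auxiliary results}
\begin{proof}[Proof of Lemma~\ref{lip}]
Write $X=X_\omega$. Since $\hat g\ge g$, we have $|A|\le\kappa$ on the intrinsic ball of radius $r$ in the graph. Near the point above $x$, a piece of uniform size is therefore a graph over its tangent plane. By minimality it satisfies uniform $C^k$ bounds. Harnack's inequality and the interior gradient estimate for the positive solution $\psi$ of \eqref{jacobi} give
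\begin{equation}\label{harnack}
|\hat\nabla\psi|(x)\le C\psi(x).
\end{equation}

The unit normal of the graph is $(X,-\psi)$. A vector $v\in T_xM$ lifts to the tangent vector $\hat v=(v,\omega(v))$. Differentiating the normal along $\hat v$ gives
$$|\nabla_vX|\le|A\hat v|,$$
where $A$ is the shape operator. If $|\omega(x)|\le1$, or if $\omega(v)=0$, the right side is at most $\sqrt2\,\kappa|v|$.

It remains to treat $|\omega(x)|>1$ and $v=\omega^\sharp/|\omega|$. The tangential part of the vertical unit vector is $\xi=|\omega|W^{-2}\hat v$. Differentiating the vertical component of the normal and using the symmetry of $A$, we get $|A\xi|=|\hat\nabla\psi|$. By \eqref{harnack},
$$|A\hat v|=\frac{W^2}{|\omega|}\,|\hat\nabla\psi|\le C\,\frac W{|\omega|}\le\sqrt2\,C .\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{two}]
Let $u_j$ be the primitive of $\omega_j$ on $B$ with $u_j(x_j)=0$. Its epigraph $E_j=\{(y,s)\ ;\ u_j(y)<s\}$ is calibrated in $B\times\R$ by $(X_{\omega_j},-1/W_j)$. By (G1), a subsequence converges to a minimizing set $E$ with $(x,0)\in\partial E$. We may assume that $\{u_j<s\}$ converges in $L^1(B)$ to the slice $E_s$ for a.e.\ $s$.

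The slices increase with $s$. Let $P_\pm$ be their limits as $s\to\pm\infty$. The cylinders $P_\pm\times\R$ are limits of vertical translates of $E$. Hence they are minimizing, and so are $P_\pm$. Moreover,
\begin{equation}\label{squeeze}
P_-\times\R\ \subset\ E\ \subset\ P_+\times\R .
\end{equation}

Suppose that $x\notin\partial P_-\cup\partial P_+$, and choose a closed ball $B'\subset B$ about $x$ which misses both boundaries. By (G1) applied to the translates, $\partial E$ misses $B'\times\{-s,s\}$ for some large $s$. So does $\partial E_j$ for large $j$. Since $u_j(x_j)=0$, it follows that $|u_j|<s$ on $B'$. By (G4), both $W_j(x_j)$ and $|A_j|(x_j)$ are bounded. This proves (a).

In case (b), the same argument gives $x\in\partial P$ for $P=P_-$ or $P=P_+$. Suppose that $x$ is a regular point of $\partial P$. By \eqref{squeeze}, a tangent cone of $E$ at $(x,0)$ contains, or is contained in, a half-space. By (G2) the point $(x,0)$ is regular. Then $\partial E_j$ converges smoothly near it, contrary to $|A_j|(x_j)\to\infty$.

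For (c), let $Z\in\cZ(\rho)$ and $0\le\zeta\le1$. Lemma~\ref{coarea}, the bound \eqref{gap} and Fatou's lemma give
$$\int_\R\Exc_Z(E_s;\zeta)\,ds\le|M| .$$
The integrand therefore tends to zero along suitable sequences $s\to\pm\infty$. Lower semicontinuity gives $\Exc_Z(P_\pm;\zeta)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cones}]
We first claim that two sets $P,P'$ calibrated in $\R^n$ by one field are equal or have disjoint boundaries. If the boundaries meet, then by (G3) they have a common regular point. Remove the singular points of $\partial P'$ from the regular part of $\partial P$. What remains is connected and dense in $\partial P$, by (G2) and (G3). The common regular points form a closed subset of it, which is open by Lemma~\ref{basic}(c). So $\partial P\subset\partial P'$. By symmetry the boundaries coincide. They have the same normals, and the claim follows.

Blowing down, we see that $C$ and $C'$ are calibrated by one field. Their boundaries share the origin, so $C'=C$. If $C+y=C$, dilation gives the conclusion.

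Otherwise $\partial C$ and $\partial C+y$ are disjoint. By dilation, each line parallel to $y$ meets $\partial C$ at most once. In particular $\pm y\notin\partial C$, so $\partial C$ misses conical neighborhoods of $y$ and of $-y$. If these two points were on the same side of $\partial C$, every such line would begin and end on that side and could never visit the other, which is impossible. So every such line meets $\partial C$ exactly once, at a locally bounded height. The closed set $\partial C$ is thus the graph of a continuous function. By (G2) it is smooth, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dim}]
Let ${\cal C}$ be the family of minimizing cones in $\R^n$ which are singular at $0$. By (G1) it is compact in $L^1_{loc}$. Fix a rotation invariant distance for this topology. For $C\in{\cal C}$, the subspace
$$V_C=\{y\ ;\ C+ty=C\ \text{ for all }t\}$$
consists of singular points, so $\dim V_C\le n-8$.

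For each $x\in S(Z)$ choose a set $P_x$ which is calibrated by $Z$ in a ball $B(x,r_x)$ and singular at $x$. Let $S_{\delta,k}$ be the set of $x\in S(Z)$ with the following property: $r_x\ge1/k$, and for all $r\le1/k$ the dilation of $P_x$ by $1/r$, in normal coordinates at $x$, lies within distance $\delta$ of ${\cal C}$. By (G2), $S(Z)=\bigcup_kS_{\delta,k}$ for every $\delta>0$.

We claim that for each $\varepsilon>0$ there is $\delta>0$ such that, for all $k$, all $x\in S_{\delta,k}$ and all $r\le\delta/k$, the set $S_{\delta,k}\cap B(x,r)$ lies within $\varepsilon r$ of a subspace of dimension at most $n-8$ in normal coordinates at $x$.

If not, take counterexamples $k_j,x_j,r_j$ with $\delta_j\to0$, and dilate by $1/r_j$ about $x_j$. Along a subsequence, the fields converge weakly-$*$ to a calibration on $\R^n$, and the sets $P_{x_j}$ converge to some $C\in{\cal C}$. There are points $y_j\in S_{\delta_j,k_j}\cap B(x_j,r_j)$ whose images stay at distance at least $\varepsilon$ from $V_C$. Along a further subsequence these images converge to a point $y\notin V_C$, and the sets $P_{y_j}$ converge to $y+C'$ with $C'\in{\cal C}$. The limit field calibrates both $C$ and $y+C'$. This contradicts Lemma~\ref{cones}.

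By the claim, $S_{\delta,k}\cap B(x,r)$ is covered by at most $c\,\varepsilon^{-(n-8)}$ balls of radius $c\,\varepsilon r$ centered in $S_{\delta,k}$, where $c=c(n)$. Iteration gives
$$\dim S_{\delta,k}\le\frac{\log(c\,\varepsilon^{-(n-8)})}{\log(1/(c\,\varepsilon))} .$$
The same bound holds for the countable union $S(Z)$. Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{collar}]
Let $\mu\ge0$ be the first eigenvalue of the Jacobi operator of $\Sigma$, and $\phi>0$ an eigenfunction. The operator is invertible on $\phi^\perp$. The implicit function theorem gives $v_t\perp\phi$, with $v_t=O(t^2)$, such that the normal graph $\Sigma_t$ of $t\phi+v_t$ has mean curvature
$$H_t=c(t)\phi,\qquad c(0)=0,\quad c'(0)=\mu .$$
Here $\phi$ is carried to $\Sigma_t$ by the graph map. For small $t$ these graphs form a smooth foliation, with unit normal $\nu$ and normal speed $w>0$. For a function $f$ and a field $Y$ tangent to the leaves,
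\begin{equation}\label{divf}
\dv(f\nu+Y)=\nu(f)+fH_t+w^{-1}\dv_{\Sigma_t}(wY).
\end{equation}
Put $a(t)=|\Sigma_t|$. Then $a'(t)=c(t)m(t)$, where $m(t)=\int_{\Sigma_t}\phi w>0$.

If $\mu>0$, then $H_t$ has the sign of $t$, and $I=\{0\}$. Solve $\nu(f)=-fH_t$ with $f=1$ on $\Sigma$. Then $0<f<1$ off $\Sigma$, and $X_\Sigma=f\nu$ is the required field.

If $\mu=0$, take $f=a(0)/a(t)$. Then
$$w\big(\nu(f)+fH_t\big)=a'(t)\,f\left(\frac{\phi w}{m(t)}-\frac1{a(t)}\right).$$
The last bracket has mean zero on $\Sigma_t$. Let $q_t$ be the solution with mean zero of $\Delta_{\Sigma_t}q_t=-f\,(\phi w/m-1/a)$, and put $Y_0=w^{-1}\nabla_{\Sigma_t}q_t$. By \eqref{divf}, the smooth field
$$X_\Sigma=f\nu+a'(t)Y_0$$
is divergence free.

To estimate its length we use Glaeser's inequality for $e(t)=a(t)-a(0)\ge0$. Since $e'(0)=e''(0)=0$, for any $\kappa>0$ we can choose $\tau$ so that $|e''|\le\kappa$ on $[-2\tau,2\tau]$. For $|t|<\tau$ we have $|e'(t)|\le\kappa\tau$, and hence
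$$0\le e\big(t-e'(t)/\kappa\big)\le e(t)-\frac{e'(t)^2}{2\kappa} .$$
As $f^2\le f=1-e/a$, for small $\kappa$ we obtain
$$|X_\Sigma|^2\le1-\frac ea+2\kappa e\sup|Y_0|^2\le1-\frac e{2a} .$$
Where $e=0$ we have $f=1$ and $a'=0$, so $X_\Sigma=\nu$.
\end{proof}

\subsection{Proof of the main Theorem}
The maximizer $X$ is given by Corollary~\ref{limit}.

\medskip\noindent{\bf i) and ii).} Let $S'$ be the closed set of points which have no neighborhood on which $|A_\lambda|$ is bounded uniformly in $\lambda$. Lemma~\ref{two}(b),(c) gives $S'\subset S$. By Lemma~\ref{lip}, the fields $X_\lambda$ are locally equi-Lipschitz on $M\setminus S'$. So they converge there locally uniformly, and $X$ is locally Lipschitz on $M\setminus S'$.

By Lemma~\ref{basic}(b), no calibration of class $\rho$ has a Lebesgue point in $S$. Applied to $X$, this gives $S\subset S'$. Hence $S=S'$. This set is empty for $n\le7$ by (G2). For $n\ge8$ it lies in $S(X)$, and Lemma~\ref{dim} applies.

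If $n\le7$, Lemma~\ref{two}(b) and (G2) bound $|A|$ uniformly over {\em all} solutions of \eqref{mse}. The Lipschitz constant of $X$ is then independent of $\rho$. The statement about the flow follows because $X$ is Lipschitz and divergence free.

\medskip\noindent{\bf iii).} On $K\setminus S$ we have $X=\nu$ by Lemma~\ref{basic}(b). Conversely, if $x\notin S$ and $|X(x)|=1$, then $W_\lambda(x)\to\infty$, and $x\in K$ by Lemma~\ref{two}(a),(c). Thus
$$M\setminus K=\{x\notin S\ ;\ |X(x)|<1\},$$
which is open. On this set the forms $\omega_\lambda$ stay locally bounded as $\lambda\to1$, so $X$ is smooth there by (G4).

If $\Mass(T)=\pair\rho{[T]}$, the sublevel sets of the local primitives of $T$ are $\rho$-calibrated by Lemma~\ref{coarea}. By the coarea formula $T$ is supported in $K$.

\medskip\noindent{\bf iv).} Clearly (a) implies (b). Assume (b), and let $v$ be an integer-valued local primitive of a minimizer. The sets $\{v<k\}$ are calibrated by $Z$, by Lemma~\ref{coarea}. By Lemma~\ref{basic} their boundaries are regular with normal $Z$, and two of them coincide near any common point. Only finitely many meet a given compact set, by the monotonicity formula and the finiteness of the mass. This proves (c) and \eqref{cal}.

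Now choose $\rho$ with $\|\rho\|_*=1$ and $\pair\rho h=\|h\|$. For $n\le7$ the field $X$ satisfies (b), by (ii). It remains to prove that (c) implies (a).

\smallskip\noindent{\it Step 1: the leaves.} Call a connected component of a minimizer a {\em leaf}. For a minimizer $\sum m_i\Sigma_i$ we have $\pair\rho{[\Sigma_i]}\le|\Sigma_i|$, and the sums with weights $m_i$ are equal. Hence
\begin{equation}\label{leaf}
\pair\rho{[\Sigma]}=|\Sigma|\qquad\text{for every leaf }\Sigma .
\end{equation}
So each leaf has least area in its own class, and locally bounds a set calibrated by $X$. By Lemma~\ref{basic}(c), two leaves which meet are equal and have the same normal. Their union $\Lambda$ is compact by (G1), and carries a well defined normal $\nu$.

Fix a leaf $\Sigma$ and its collar from Lemma~\ref{collar}. After shrinking the collar we have
\begin{equation}\label{local}
\Lambda\cap\text{collar}=\bigcup_{t\in I}\Sigma_t,\qquad X_\Sigma=\nu\ \text{ on this set}.
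\end{equation}
Indeed, for $t\in I$ we may replace $\Sigma$ by $\Sigma_t$ in a minimizer, so $\Sigma_t$ is a leaf.

Conversely, let $L_j$ be leaves whose distance to $\Sigma$ tends to zero. Minimizers containing them subconverge to a minimizer which meets $\Sigma$, and so has $\Sigma$ as a component. By Hausdorff convergence and connectedness, $L_j$ lies in the collar for large $j$. Now a leaf $L$ in the collar is homologous there to $k\Sigma$ for some integer $k$. Minimality gives $|L|\le|k||\Sigma|$, while the flux of $X_\Sigma$ through $L$ is $k|\Sigma|$. Thus $X_\Sigma$ is a unit normal along $L$. By Lemma~\ref{collar}, $L=\Sigma_t$ for some $t\in I$. This proves \eqref{local}.

\smallskip\noindent{\it Step 2: a smooth calibration near $\Lambda$.} By \eqref{local}, $\nu$ is smooth and divergence free in the interior of $\Lambda$. The topological frontier $\Gamma$ of $\Lambda$ meets each collar in the leaves $\Sigma_t$ with $t\in\partial I$, and $\partial I$ is closed and nowhere dense. So each leaf of $\Gamma$ has a neighborhood in $\Gamma$ which is compact, relatively open, a union of leaves, and contained in its collar.

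Take a finite subcover and successive differences. This splits $\Gamma$ into disjoint compact sets $\bigcup_{t\in I_i}\Sigma^i_t$, each lying in the collar of a leaf $\Sigma^i$. For small $r>0$ the sets
$$U_i=\bigcup\{\Sigma^i_t\ ;\ {\rm dist}(t,I_i)\le r\}$$
are disjoint, and each is a finite union of closed slabs. A face of a slab misses $\Gamma$, so it lies either in the interior of $\Lambda$ or outside $\Lambda$.

Therefore $U=\Lambda\cup\bigcup U_i$ is a compact neighborhood of $\Lambda$, bounded by the faces which lie outside $\Lambda$. Define $X_1=X_{\Sigma^i}$ on $U_i$ and $X_1=\nu$ on $\Lambda$. By \eqref{local} this is a smooth calibration on $U$, with $|X_1|<1$ off $\Lambda$. If $U=M$ we are done.

Otherwise, consider the part of a slab between a component of $\partial U$ and the nearest leaf of $\Lambda$ in that slab. Call it an {\em end}, and relabel its hypersurfaces as $\Sigma_t$, $0<t\le1$, with $\Sigma_0\subset\Lambda$ and $\Sigma_1\subset\partial U$. There are finitely many ends, and they are disjoint from $\Lambda$ and from each other. For $0<s<1$ let $N_s$ be the union of $M\setminus U$ with the parts $t\ge s$ of the ends. It is a compact smooth domain disjoint from $\Lambda$. Let $V$ be the union of the parts $1/3\le t\le2/3$.

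\smallskip\noindent{\it Step 3: a flow which is short away from $\Lambda$.} Choose a smooth $\theta:M\to[0,1]$ which equals $1$ on $N_{1/3}$ and vanishes near $\Lambda$. Put $g_\sigma=(1-\sigma\theta)^{2/(n-1)}g$. By (G1), for small $\sigma>0$ the $g_\sigma$-minimizers of $h$ avoid the support of $\theta$. Fix such a $\sigma$. By (G5), $h$ has the same norm for $g_\sigma$ as for $g$.

Choose $\rho'$ of unit dual $g_\sigma$-norm with $\pair{\rho'}h=\|h\|$. As in Step~1, it satisfies \eqref{leaf}. Apply Lemma~\ref{lambda} to $g_\sigma$ and $\rho'$ with $1/\lambda=1+\delta$. Divide the resulting field by $\lambda$, and pass to the $g$-flow with the same $(n-1)$-form. For each $0<\delta\le\sigma/2$ we obtain a smooth flow $X_0$ with
$$|X_0|\le(1+\delta)(1-\sigma\theta),$$
and, in every end,
\begin{equation}\label{flux}
\int_{\Sigma_t}X_0\cdot\nu=\int_{\Sigma_t}X_1\cdot\nu=|\Sigma_0| .
\end{equation}
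There is $\beta>0$, independent of $\delta$, such that $|X_0|\le1-\beta$ on $N_{1/3}$ and $|X_1|\le1-\beta$ on $V$.

\smallskip\noindent{\it Step 4: a strict cut inequality.} We show that there are $s<1/3$ and $\varepsilon>0$ such that, on $N=N_s$ with outer normal $\nu_N$,
\begin{equation}\label{cut}
\Big|\int_{F\cap\partial N}X_1\cdot\nu_N\Big|\le(1-\varepsilon)\Per(F).
\end{equation}
Here $F=\{u>c\}$, where $u\in C^\infty(N)$ and $c$ is a regular value of $u$ and of $u|_{\partial N}$. The perimeter is taken in the interior of $N$.

Let $\chi:M\to[0,1]$ be smooth, equal to $1$ outside $N_{1/3}$ and to $0$ on $N_{2/3}$. Put $Y=\chi X_1+(1-\chi)X_0$. Then $\dv Y=\nabla\chi\cdot(X_1-X_0)$ is supported in $V$ and bounded by $3\sup|\nabla\chi|$. By \eqref{flux} it has mean zero on each component of $V$. The relative isoperimetric inequality in these components gives
$$\Big|\int_F\dv Y\Big|\le C\Per(F;V)^{n/(n-1)},$$
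with $C$ independent of $s$ and $\delta$. Fix $\gamma>0$ with $C\gamma^{1/(n-1)}\le\beta/2$, and put $b=\sup_s|\partial N_s|$.

On each $\Sigma_s$, both $X_0\cdot\nu$ and $X_1\cdot\nu$ are at most $1+\delta$. So \eqref{flux} gives
$$D:=\int_{\partial N}|(X_1-X_0)\cdot\nu_N|\le2\sum_{\rm ends}\big((1+\delta)|\Sigma_s|-|\Sigma_0|\big).$$
Fix $s$ and $\delta$ so small that $D+2b\delta\le\beta\gamma/2$. There are three cases.

If $\Per(F)\ge2b$, then \eqref{cut} holds with $\varepsilon=1/2$.

If $\Per(F;V)\le\gamma$, apply the divergence theorem to $Y$ on $F$. Since $Y=X_1$ on $\partial N$, the left side of \eqref{cut} is at most
$$\int_{\partial F\cap\,{\rm int}N}|Y|+\frac\beta2\Per(F;V).$$
Now $|Y|\le1-\beta$ on $V$ and $\max_N|Y|<1$. So \eqref{cut} holds with $\varepsilon=\min(\beta/2,\,1-\max_N|Y|)$.

If $\Per(F;V)>\gamma$ and $\Per(F)<2b$, apply the divergence theorem to $X_0$. The left side of \eqref{cut} is at most
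$$D+(1+\delta)\Per(F)-\beta\gamma\le\Per(F)-\frac{\beta\gamma}2\le\Big(1-\frac{\beta\gamma}{4b}\Big)\Per(F).$$
This proves \eqref{cut}.

\smallskip\noindent{\it Step 5: the extension.} The choice $F=N$ shows that $X_1\cdot\nu_N$ has mean zero on $\partial N$. By Sard's theorem and the coarea formula, \eqref{cut} then yields
$$\Big|\int_{\partial N}u\,X_1\cdot\nu_N\Big|\le(1-\varepsilon)\int_N|\nabla u|\qquad\text{for all }u\in C^\infty(N).$$
By the Hahn--Banach theorem there is a measurable field $X_2$ on $N$ with $|X_2|\le1-\varepsilon$ and
$$\int_NX_2\cdot\nabla u=\int_{\partial N}u\,X_1\cdot\nu_N\qquad\text{for all }u\in C^\infty(N).$$
The field equal to $X_2$ on $N$ and to $X_1$ elsewhere is a calibration on $M$. It is smooth outside $N$, and its length is bounded away from $1$ on $N_{s/2}$. Lemma~\ref{smooth} gives a smooth calibration $Z$ with $Z=\nu$ on $\Lambda$. Its flux through a minimizer is $\|h\|$, which proves (a).

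\medskip\noindent{\bf v).} On $\R^n/\mathbb Z^n$ take $g=a^{2/(n-1)}|dx|^2$ with $a^2=1+\sin^2\pi x_2$. Through the relation $\iota_Z{\rm vol}=\iota_Jdx$, calibrations correspond to Euclidean divergence free fields $J$ with $|J|\le a$. The class is given by the mean of $J$. Let $\rho$ be the class of
$$J_0=(|\sin\pi x_2|,\,1,\,0,\dots,0).$$
The flux of $J_0$ through $\{x_2=0\}$ equals the area of this hypersurface, so $\|\rho\|_*=1$.

Let $J$ be any calibration of class $\rho$, and $\bar J(x_2)$ its average over the other variables. The divergence condition and the class give $\bar J_2\equiv1$. Since $|\bar J|\le a$, we get $\bar J_1\le|\sin\pi x_2|$, and the class forces equality a.e. Hence $\bar J=J_0$. As $|J_0|=a$ and balls are strictly convex, $J=J_0$ a.e. So the only calibration of class $\rho$ is not $C^1$.

N.~Smale [Sm] constructed a closed oriented $8$-manifold with a minimizer $T$ having isolated singular points. Choose a calibration $Z$ with $\pair{[Z]}{[T]}=\Mass(T)$. Pull $Z$ and $T$ back to the product with a flat $(n-8)$-torus, and let $\rho$ be the class of the new field. Then $\|\rho\|_*=1$. By Lemma~\ref{coarea}, $S$ contains the product of a singular point with the torus. With (i) this gives $\dim S=n-8$. \hfill$\Box$

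\section{Appendix}
\begin{proof}[Proof of Proposition~\ref{exist}]
Fix a smooth $\eta_0\in h$. We use the continuity method for $\omega=\eta+du$, where $\eta=t\eta_0$ and $0\le t\le1$. For $t=0$ take $u=0$. The linearized operator is elliptic and in divergence form, hence invertible on functions of mean zero. By the standard theory of quasilinear equations [GT, Ch.~13], it suffices to bound $|du|$. Below, $C$ depends only on $(M,g)$ and $\eta_0$.

Normalize $u$ to have median zero. We have $du(X_\omega)\ge|du|-C$ pointwise. Testing \eqref{mse} with $(u-k)_+$, $k\ge0$, gives
$$\int_{\{u>k\}}|du|\le Cm(k),\qquad m(k)={\rm vol}\{u>k\}.$$
By the Sobolev and H\"older inequalities, $\Phi(k)=\int(u-k)_+$ satisfies $\Phi\le Cm^{1+1/n}$. Since $\Phi'=-m$, the function $\Phi^{1/(n+1)}$ decreases at a rate at least $1/C$ until it vanishes. So $u\le C$, and in the same way $u\ge-C$.

For the gradient we use a maximum principle argument in the manner of Korevaar [K]. Locally $u$ is the difference of the height function of the graph, which is $\hat g$-harmonic, and a primitive of $\eta$. By minimality, $\hat\Delta$ of the latter is the trace of its Hessian on the tangent plane of the graph. Hence $|\hat\Delta u|\le C$. Evaluating $du$ in the direction of $\omega^\sharp$ gives $|du|_{\hat g}\ge(|\omega|-C)/W$. By \eqref{jacobi},
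$$\hat\Delta\log W\ge|\hat\nabla\log W|^2-C .$$
At a maximum point of $\log W+\kappa u$ we therefore have
$$0\ge\kappa^2|du|^2_{\hat g}-C-C\kappa .$$
For a large fixed $\kappa$ this forces $|du|_{\hat g}\le1/2$, and so $W\le C$ at that point. Since $u$ is bounded, $W$ is bounded on $M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{smooth}]
By Hodge theory, $\iota_Z{\rm vol}=\alpha_0+d\alpha$ with $\alpha_0$ harmonic and $\alpha$ coexact. Elliptic regularity shows that $\alpha\in W^{1,p}$ for all $p<\infty$, so $\alpha$ is continuous. It also shows that $\alpha$ is smooth outside $N$.

Let $\chi_i$ be a finite partition of unity subordinate to charts. Let $\alpha_r$ be the sum of the mollifications of $\chi_i\alpha$ at scale $r$ in these charts. Then $\alpha_r\to\alpha$ uniformly. The mollifications of $d\chi_i\wedge\alpha$ add up to $o(1)$, and those of $\chi_i\alpha_0$ add up to $\alpha_0+o(1)$, uniformly. So $\alpha_0+d\alpha_r$ differs by $o(1)$ from the sum of the mollifications of $\chi_i\,\iota_Z{\rm vol}$. Hence
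$$|\alpha_0+d\alpha_r|\le1-\varepsilon+o(1)$$
uniformly on compact subsets of $O$.

Choose $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$ and $\zeta=1$ near $N$. The form
$$\alpha_0+d\big((1-\zeta)\alpha+\zeta\alpha_r\big)=(1-\zeta)\,\iota_Z{\rm vol}+\zeta(\alpha_0+d\alpha_r)+d\zeta\wedge(\alpha_r-\alpha)$$
is smooth and closed, and it agrees with $\iota_Z{\rm vol}$ outside the support of $\zeta$. On that support its norm is less than $1$ for small $r$.
\end{proof}

\begin{center}{\bf References}\end{center}
\begin{description}
\item{[AB]} F. Auer \& V. Bangert: {\it Minimising currents and the stable norm in codimension one}, C. R. Acad. Sci. Paris {\bf 333} (2001).
\item{[Ba]} A. Backus: {\it The canonical lamination calibrated by a cohomology class}, arXiv preprint, 2024.
\item{[BC]} V. Bangert \& X. Cui: {\it Calibrations and laminations}, Math. Proc. Cambridge Philos. Soc. {\bf 162} (2017).
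\item{[Be]} P. Bernard: {\it Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds}, Ann. Sci. \'Ecole Norm. Sup. {\bf 40} (2007).
\item{[BG]} E. Bombieri \& E. Giusti: {\it Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. {\bf 15} (1972).
\item{[CGN]} A. Chambolle, M. Goldman \& M. Novaga: {\it Fine properties of the subdifferential for a class of one-homogeneous functionals}, Adv. Calc. Var. {\bf 8} (2015).
\item{[CMS]} O. Chodosh, C. Mantoulidis \& F. Schulze: {\it Improved generic regularity of codimension-1 minimizing integral currents}, Ars Inven. Anal. (2024).
\item{[ET]} I. Ekeland \& R. Temam: {\it Convex Analysis and Variational Problems}, North-Holland, 1976.
\item{[F]} H. Federer: {\it Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. {\bf 24} (1974).
\item{[FH]} M. Freedman \& M. Headrick: {\it Bit threads and holographic entanglement}, Comm. Math. Phys. {\bf 352} (2017).
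\item{[FS]} A. Fathi \& A. Siconolfi: {\it Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation}, Invent. Math. {\bf 155} (2004).
\item{[G]} E. Giusti: {\it Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.
\item{[GT]} D. Gilbarg \& N. Trudinger: {\it Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\item{[HL]} R. Harvey \& H. B. Lawson: {\it Calibrated geometries}, Acta Math. {\bf 148} (1982).
\item{[K]} N. Korevaar: {\it An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. {\bf 45}, Part 2 (1986).
\item{[L]} Z. Liu: {\it Homologically area-minimizing surfaces that cannot be calibrated}, arXiv preprint, 2023.
\item{[Si1]} L. Simon: {\it Lectures on Geometric Measure Theory}, Australian National University, 1983.
\item{[Si2]} L. Simon: {\it A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. {\bf 26} (1987).
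\item{[Sm]} N. Smale: {\it Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds}, Invent. Math. {\bf 135} (1999).
\item{[So]} B. Solomon: {\it On foliations of $\R^{n+1}$ by minimal hypersurfaces}, Comment. Math. Helv. {\bf 61} (1986).
\item{[Sp]} J. Spruck: {\it Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\R$}, Pure Appl. Math. Q. {\bf 3} (2007).
\item{[SS]} L. M. Sibner \& R. J. Sibner: {\it A non-linear Hodge--de Rham theorem}, Acta Math. {\bf 125} (1970).
\item{[St]} G. Strang: {\it Maximal flow through a domain}, Math. Programming {\bf 26} (1983).
\item{[W]} G. Wolansky: {\it Optimal transportation in the presence of a prescribed pressure field}, arXiv preprint, 2003.
\item{[Z]} Y. Zhang: {\it On extending calibration pairs}, Adv. Math. {\bf 308} (2017).
\end{description}
\end{document}
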